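\documentclass[11pt]{amsart}
\usepackage[a4paper,hmarginratio=1:1,vmarginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincorr}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Int}{int}
\newcommand{\Z}{\mathbb Z}
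\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\tX}{\widetilde X}
\newcommand{\tN}{\widetilde N}

\title[Pseudo-isotopy versus isotopy for 4-manifolds]{Pseudo-isotopy versus isotopy for 4-manifolds with $\pi_2$ of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact oriented smooth 4-manifold such that $\pi_2X$ has finite rank and $\pi_1X$ contains an element of infinite order. We construct a free abelian group of infinite rank of mapping classes of $X$ which are pseudo-isotopic to the identity, but not isotopic to it even topologically. This covers every compact oriented aspherical 4-manifold that is not contractible. The classes are detected by a theta graph invariant which needs no acyclic local system. We also show that the Hatcher--Wagoner obstructions have a kernel of infinite rank under a weaker hypothesis, and that our diffeomorphisms can become trivial when $\pi_2X$ has infinite rank.
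\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a compact smooth manifold $X$, let $\mathcal P(X,\partial X)$ be the group of \emph{pseudo-isotopies}, the diffeomorphisms of $X\times I$ that fix $X\times0\cup\partial X\times I$ pointwise. Their restrictions to $X\times 1$ form a group $\Diff_{PI}(X,\partial X)$. The group $\pi_0\Diff_{PI}(X,\partial X)$ measures the failure of pseudo-isotopy to imply isotopy.

Singh \cite[Theorem A]{Singh} proved that this group has a subgroup surjecting onto $\bigoplus_{\mathbb N}\Z$ when $X$ is $S^1\times S^2\times I$, or $(M_1\#M_2)\times I$ with $M_1,M_2$ closed orientable aspherical 3-manifolds. His classes are detected by the second Hatcher--Wagoner obstruction $\Theta$, which is 2-torsion when $\pi_2X=0$.

Our first aim is to prove such a theorem without a product structure, a curvature condition, or any restriction on $\pi_1X$ beyond an element of infinite order. In Section \ref{sec:calc} we define explicit diffeomorphisms $f_{a,b}$ of $S^1\times D^3$, indexed by
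\[\mathcal A=\{(a,b)\in\Z^2\mid 0<2a<b,\ \gcd(a,b)=1\}.\]
They can be implanted in $X$ along any embedded loop.

\begin{convention}
All 4-manifolds are smooth, compact, connected and oriented. We write $\pi=\pi_1X$. The rank of an abelian group $A$ is $\dim A\otimes\Q$.
\end{convention}

\begin{mainthm}\label{A}
Let $X$ be a 4-manifold such that $\pi_2X$ has finite rank, and let $g\in\pi_1X$ have infinite order. Implant the $f_{a,b}$ along $g$. After finitely many are discarded, the others form a basis of a subgroup
\[K\cong\bigoplus_{\mathbb N}\Z\ \leqslant\ \pi_0\Diff_{PI}(X,\partial X)\]
which injects into $\pi_0\Homeo(X,\partial X)$.
\end{mainthm}

The conclusion passes to codimension zero submanifolds containing the loop. This gives the third case below, which contains Singh's theorem.

\begin{maincorr}\label{B}
The group $\pi_0\Diff_{PI}(X,\partial X)$ contains a copy of $\bigoplus_{\mathbb N}\Z$ that injects into $\pi_0\Homeo(X,\partial X)$ in each of the following cases.
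\begin{enumerate}
\item $X$ is aspherical and not contractible.
\item $X$ is a connected sum of such manifolds and copies of $S^1\times S^3$.
\item $X=M\times I$, with $M$ a compact oriented 3-manifold and $\pi_1M$ infinite.
\end{enumerate}
\end{maincorr}

A mild condition on $g$ also rules out finite generation.

\begin{mainthm}\label{C}
Let $X$ be an aspherical 4-manifold. Suppose the positive powers of some $g\in\pi_1X$ are pairwise non-conjugate. Then $\pi_0\Diff_{PI}(X,\partial X)$ is not finitely generated, and neither is the group of smooth mapping classes homotopic to the identity.
\end{mainthm}

The condition holds if $b_1(X)>0$, or if $X$ is closed and non-positively curved.

Our second aim is to show that the Hatcher--Wagoner obstructions $\Sigma$ and $\Theta$ \cite{HW} are far from complete in dimension 4. Here less is needed of $\pi_2X$. We write $\lambda=0$ if the intersection form on $\pi_2X=H_2(\tX)$ vanishes. This is automatic when $\pi$ is infinite and $\pi_2X$ has finite rank.

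\begin{mainthm}\label{D}
Let $X$ be a 4-manifold with $\lambda=0$ such that $\pi_1X$ has an element of infinite order. Then $\pi_0\mathcal P(X,\partial X)$ contains a copy of $\bigoplus_{\mathbb N}\Z$ on which $\Sigma$ and $\Theta$ vanish, and which injects into the group of topological pseudo-isotopies up to isotopy.
\end{mainthm}

Our third aim is to show that the hypothesis on $\pi_2X$ in Theorem \ref{A} cannot be dropped, or even weakened to $\lambda=0$.

\begin{mainthm}\label{E}
Suppose $X$ contains disjoint embedded 2-spheres $A_1,A_2$ with trivial normal bundles, having meridians that commute in $\pi_1(X\setminus(A_1\cup A_2))$. Then every implantation of every $f_{a,b}$ is smoothly isotopic to the identity. This applies if $X$ has an $S^2\times S^2$ summand. It also applies to the boundary sum of $S^1\times D^3$ with the $0$-trace of the Borromean rings, for which $\lambda=0$.
\end{mainthm}

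One would like to know whether $\pi_0\Diff_{PI}(X,\partial X)$ has infinite rank whenever $\pi$ has an element of infinite order. We do not settle this, for instance for $(S^1\times S^3)\#(S^2\times S^2)$. By Theorem \ref{E} a proof would need different diffeomorphisms. Nor do we address the questions in \cite{Singh} about the images of $\Sigma$ and $\Theta$.

We now describe earlier examples. Budney and Gabai treat $S^1\times D^3$, $S^1\times S^3$ and closed hyperbolic 4-manifolds \cite{BG1,BG2}, and Watanabe treats $\Sigma(2,3,5)\times S^1$ among others \cite{Wat}. Further examples detected by $\Theta$ appear in \cite{Igusa,FGHK,GN}. The closest results to ours are the following. Lin, Xie and Zhang prove case (3) of Corollary \ref{B}, in the form of an infinite rank statement \cite{LXZ}. Niu proves case (1) for closed negatively curved manifolds \cite{Niu}. Cha treats certain manifolds containing a disc with a dual sphere in the boundary \cite{Cha}. For their manifolds, Niu and Cha also obtain statements about abelianisations and retracts which we do not claim. To our knowledge case (1) is new in general, already for a product of two hyperbolic surfaces.

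Our invariant is a form of Kontsevich's theta graph integral. Equivariant versions are due to March\'e and Lescop \cite{Les} in dimension 3 and to Watanabe \cite{Wat} in dimension 4. The calculation in Section \ref{sec:calc} follows the cut-and-paste method of Kuperberg and Thurston \cite{KT}, as used in those papers. Our diffeomorphisms are barbell versions of Watanabe's theta graph surgeries; see \cite{Kos} for the relation between the two. The equivariant integrals just cited rely on a closed propagator, which need not exist here. We use a correction term instead, and the main point is to prove that it exists. That proof adapts the mod $p$ trace argument of Bass \cite{Bass}.

\section{Background}

\subsection{Homotopies to homeomorphisms}
If $\partial X\neq\emptyset$ we attach an infinite collar to $X$, and require all self-maps and homotopies to be the identity outside a compact set. Let $\G(X)$ be the set of homotopy classes of paths $h_s$ in $\Map(X,\partial X)$ from the identity to a homeomorphism. It is a group under composition. The product $[h'][h]$ is also represented by $h$ followed by $h'_s\circ h_1$. There is an exact sequence
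\begin{equation}\label{exact}
\pi_1\Map(X,\partial X)\longrightarrow\G(X)\longrightarrow\pi_0\Homeo(X,\partial X),
\end{equation}
in which the first group is abelian and has central image.

\subsection{Diffeomorphisms of $S^1\times D^3$}\label{sec:N}
Let $N=S^1\times D^3$. Since $N$ is a product with an interval, $\pi_0\Diff(N,\partial N)$ and $\pi_0\mathcal P(N,\partial N)$ are abelian. The universal cover $\tN=\R\times D^3$ is convex. So every $f\in\Diff(N,\partial N)$ is joined to the identity by a straight line homotopy, and any two homotopies rel boundary from the identity to $f$ are homotopic. An embedding $N\subset X$ therefore gives a homomorphism $\pi_0\Diff(N,\partial N)\to\G(X)$.

Every such $f$ is pseudo-isotopic to the identity. Indeed the homotopy gives a homotopy equivalence of $N\times I$ which is a diffeomorphism on the boundary, and the smooth structure set of $S^1\times D^4$ rel boundary is trivial \cite[\S15A]{Wall}.

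\subsection{Barbell twists}
A \emph{barbell} consists of two disjoint oriented 2-spheres $S_1,S_2$ with trivial normal bundles, the \emph{cuffs}, joined by an arc, the \emph{bar}. Budney and Gabai define a diffeomorphism $T$, the \emph{twist}, supported in a regular neighbourhood $\mathcal B$ of the barbell. We use three properties; see \cite[\S5]{BG1} and \cite[\S1]{Liu}.
\begin{enumerate}[(B1)]
\item Up to isotopy, $T$ depends only on the cuffs and on the homotopy class of the bar in their complement.
\item If $\xi$ is a closed 2-form on $\mathcal B$, then $T^*\xi-\xi$ represents the class in $H^2_c(\Int\mathcal B)$ dual to $\pm(\xi(S_1)S_2-\xi(S_2)S_1)$, with a universal sign.
\item In a regular neighbourhood of four disjoint spheres joined by a tree, the twist with cuffs $S_1\#A_1$ and $S_2\#A_2$ is the product of the twists with cuffs $(S_1,S_2)$, $(S_1,A_2)$, $(A_1,S_2)$ and $(A_1,A_2)$. All bars and tubes follow the tree.
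\end{enumerate}
Property (B3) is a case of \cite[Theorem 1.2]{Liu}. By that theorem, a mapping class of $\natural^n(S^2\times D^2)$ is determined by its homological variation and by its extension over an unknotted embedding in $D^4$. The extension is trivial for all five twists.

\section{The invariant $Z$}

\subsection{Weights and primitives}
Fix a metric on $X$, cylindrical on the collar, and $\varepsilon>0$ much smaller than the injectivity radius. For $k\in\pi$ put
\[\Delta_k=\{(x,kx)\}\subset O_k=\{(x,y)\mid d(kx,y)<\varepsilon\}\subset\tX^2.\]
The $O_k$ have disjoint closures. An element $(c,c')\in\pi\times\pi$ carries $\Delta_k$ to $\Delta_{c'kc^{-1}}$. We call a form \emph{invariant} if it is preserved by the diagonal copy of $\pi$, and we then write $\eta_k$ for the translate of $\eta$ by $(1,k)$. Wedge products are written by juxtaposition.

Cutting off a global angular form gives an invariant 3-form $\vartheta$ on $\tX^2\setminus\Delta_1$, supported in $O_1$, such that $U=d\vartheta$ extends to a Thom form of $\Delta_1$. The swap $(x,y)\mapsto(y,x)$ preserves the orientations of $\tX^2$ and $\Delta_1$, so we may assume that it preserves $\vartheta$.

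\begin{definition}
A \emph{weight} consists of an alternating function $\phi\colon\pi^3\to\R$ and 3-forms $\alpha_{ij}=-\alpha_{ji}$ on $\tX^2$, for $i,j\in\pi$. We require both to be equivariant for the action $k\mapsto c'kc^{-1}$ of $\pi\times\pi$ on indices, and
\begin{equation}\label{weight}
d\alpha_{ij}=\sum_k\phi(i,j,k)U_k,\qquad \alpha_{ij}=0\ \text{ on }O_i\cup O_j.
\end{equation}
Its \emph{support} is $\mathcal S=\{k\in\pi\mid\alpha_{1k}\neq0\}$.
\end{definition}

Note that $\phi(i,j,k)\neq0$ implies $i^{-1}j\in\mathcal S$. Let $h$ be a smooth path from the identity to a diffeomorphism, stationary near its ends. Lift it to $\tX$ starting at the identity. Applying the lift to both coordinates gives $H\colon\tX^2\times I\to\tX^2$, which maps $\Delta_k\times I$ into $\Delta_k$. Put $F=H|_{s=1}$.

\begin{definition}
A \emph{primitive} for $h$ is an invariant 3-form $\omega$ on $(\tX^2\setminus\Delta_1)\times I$ such that
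\begin{enumerate}[(P1)]
\item $d\omega=H^*U$, $\omega|_{s=0}=\vartheta$ and $\omega|_{s=1}=F^*\vartheta$;
\item $\omega$ vanishes near $\Delta_k\times I$ for each $k\in\mathcal S$;
\item $\omega=\vartheta$ outside a subset of $\tX^2\times I$ that is compact modulo $\pi$.
\end{enumerate}
\end{definition}

Given a primitive, define
\begin{equation}\label{Phi}
\Phi=\frac16\sum_{i,j,k}\phi(i,j,k)\,\omega_i\omega_j\omega_k-\frac12\sum_{i,j}H^*\alpha_{ij}\,\omega_i\omega_j .
\end{equation}
By (P2), each term extends by zero over the singular sets of its factors. By (P3), the sums are locally finite, and $\Phi$ descends to a compactly supported 9-form on $X^2\times I$. We set
\[Z(h,\omega)=\int_{X^2\times I}\Phi.\]

The same formula makes sense over a larger parameter space, and there $\Phi$ is closed. Indeed, since $\alpha_{ij}U_i=\alpha_{ij}U_j=0$, both parts of \eqref{Phi} have derivative $\frac12\sum\phi(i,j,k)H^*U_k\,\omega_i\omega_j$.

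\subsection{Topological invariance}
\begin{proposition}\label{invariance}
The classes represented by smooth paths that end at a diffeomorphism and admit a primitive form a subgroup $\G_0\leqslant\G(X)$. The number $Z(h,\omega)$ depends only on the class of $h$, and defines a homomorphism $Z\colon\G_0\to\R$.
\end{proposition}

\begin{proof}
Let $(h^0,\omega^0)$ and $(h^1,\omega^1)$ represent the same class. Join them by a continuous family $h^\tau$, $\tau\in I$, of paths ending at homeomorphisms, and write $H,F$ for the associated families. Let $\nu_k(\delta)$ be the $\delta$-neighbourhood of $\Delta_k$. Choose $\delta$ so small that $\omega^0,\omega^1$ vanish on $\nu_k(2\delta)$ for $k\in\mathcal S$, and that $H$ maps the closure of $\nu_1(2\delta)$ into $O_1$. Also $F$ maps the complement of $\nu_1(\delta)$ away from $\Delta_1$.

The last two properties survive a $C^0$-small perturbation of $h^\tau_s$. So we may assume the family is smooth and has these properties, although $h_1^\tau$ may no longer be a homeomorphism.

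Let $\mathcal K=\int_0^\tau\iota_{\partial_\tau}$ be the usual homotopy operator. Outside $\nu_1(\delta)$ put
\[\Omega=\omega^0+\mathcal KH^*U+d(s\,\mathcal KF^*\vartheta).\]
Then $d\Omega=H^*U$. The form $\Omega$ restricts to $\omega^0$ at $\tau=0$, to $\vartheta$ at $s=0$, and to $F^*\vartheta$ at $s=1$. It satisfies (P3) and vanishes on $\nu_k(2\delta)$ for $k\in\mathcal S$. Hence \eqref{Phi} defines a closed compactly supported form on $X^2\times I^2$. This form vanishes at $s=0,1$ because $\vartheta_i\vartheta_j=0$. By Stokes' theorem, $Z(h^0,\omega^0)=Z(h^1,\omega')$, where $\omega'=\Omega|_{\tau=1}$.

It remains to compare $\omega'$ with $\omega^1$. Their difference is closed and vanishes at $s=0,1$. So $\omega^1-\omega'=d\eta$, where $\eta=\int_0^s\iota_{\partial_s}(\omega^1-\omega')$. Apply the same argument to $\omega'+d(\tau\eta)$, keeping the path $h^1$ fixed. At $s=1$ this form is $F^*\vartheta+d\tau\,\eta$. Every term of $\Phi$ there contains $d\tau$ twice, or $F^*(\vartheta_i\vartheta_j)$, or $F^*(\alpha_{ij}\vartheta_i)$, and so vanishes. Thus $Z(h^1,\omega')=Z(h^1,\omega^1)$.

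Finally, reparametrise so that primitives are stationary near the ends. If $h,h'$ have primitives $\omega,\omega'$, then $\omega$ followed by $F^*\omega'$ is a primitive for the product, and the integrals add. Reversing $(F^{-1})^*\omega$ gives a primitive for the inverse.
\end{proof}

\begin{remark}\label{shrink}
We may shrink $\varepsilon$ at will. Changing the cut-off replaces $\vartheta$ by $\vartheta+\zeta$, with $\zeta$ smooth and supported in $O_1$. Replace $\alpha_{ij}$ by $\alpha_{ij}+\sum_k\phi(i,j,k)\zeta_k$, and $\omega$ by $\omega+H^*\zeta$. Since $\zeta_i\zeta_j=0=\alpha_{ij}\zeta_i$, the form $\Phi$ is unchanged.
\end{remark}

\begin{remark}\label{obstruction}
To construct a primitive, start with $\omega^0=\vartheta+\rho(s)(F^*\vartheta-\vartheta)$, where $\rho$ is $0$ near $s=0$ and $1$ near $s=1$. Suppose $W'\subset\tX^2/\pi$ is open, and the support of the closed 4-form $H^*U-d\omega^0$ has compact closure in $W'\times(0,1)$. By Poincar\'e--Lefschetz duality, the obstruction to achieving (P1) by a correction with the same support condition lies in $H_5(W',W'\cap\Delta_1;\R)$.
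\end{remark}

\section{Existence of weights}

For $(a,b)\in\mathcal A$, define $\psi_{a,b}\colon\Z^3\to\Z$ to be alternating, translation invariant and even, with $\psi_{a,b}(0,a,b)=1$, and zero wherever these rules do not force a value. This is consistent because $2a\neq b$. Call a triple of integers \emph{primitive} if its differences have greatest common divisor $1$.

Let $g\in\pi$ have infinite order. Suppose that $(g^{n_0},g^{n_1},g^{n_2})$ and $(g^{n_0'},g^{n_1'},g^{n_2'})$ lie in the same $\pi\times\pi$-orbit, with $\mathbf n'$ primitive. Then some conjugate of $g$ is a power $g^e$, and $\mathbf n=e\mathbf n'$ up to translation. If $\mathbf n$ is also primitive then $e=\pm1$.

Hence the values of $\psi_{a,b}$ on its support extend to an invariant alternating function $\phi_{a,b}$ on $\pi^3$, zero on all other orbits. On primitive triples $\phi_{a,b}(g^{n_0},g^{n_1},g^{n_2})=\psi_{a,b}(\mathbf n)$. For fixed $n_0,n_1$ only finitely many $n_2$ give a non-zero value.

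\begin{proposition}\label{existence}
If $\lambda=0$, then $\phi_{a,b}$ is part of a weight whose support consists of the conjugates of $g^{\pm a}$, $g^{\pm b}$ and $g^{\pm(b-a)}$.
\end{proposition}

We write $Z_{a,b}$ for the resulting invariant. The proof needs one lemma.

\subsection{Intersections with the diagonals}
Fix $u\in\pi$ of infinite order, with centraliser $C$. Put $Y=\tX/C$ and $W=\tX^2/C$. For $k\in C$, the image of $\Delta_k$ in $W$ is a properly embedded submanifold which depends only on the conjugacy class of $k$ in $C$. Given $w\in H_4(W,O_1\cup O_u;\Z)$ and $k\neq1,u$, let $n_w(k)$ be its intersection number with $w$.

Call $k\in C$ \emph{rational} if $k^m=u^{mr}$ for some integer $m>0$ and some $r\in\frac1m\Z$. The number $r=r(k)$ is a conjugacy invariant, and $r(ku)=r(k)+1$.

\begin{lemma}\label{key}
Suppose $\lambda=0$. If $k$ is rational and $r(k)\neq0,1$, then $n_w(k)=n_w(k^{-1}u)$.
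\end{lemma}

\begin{proof}
\textbf{Step 1:} \emph{translation into matrices.} Triangulate $X$ with mesh much smaller than $\varepsilon$. The simplicial chain complex $\mathcal C$ of $\tX$ is free over $\Z C$, with one basis element for each simplex of $Y$. Call an endomorphism \emph{finite} if its matrix has finitely many non-zero entries.

Give $W$ the cells $\sigma^*\times\sigma'$, where $\sigma^*$ is the cell dual to $\sigma$, and associate to such a cell the elementary map $\sigma\mapsto\pm\sigma'$. This identifies $(4+j)$-chains of $W$ with finite endomorphisms of degree $j$. The boundary becomes $\pm[\partial,-]$, and translation by $(1,u)$ becomes multiplication by $u$. A 4-cell meets $\Delta_k$ only if $\sigma'=k\sigma$. So, as in the Lefschetz--Hopf formula, intersection with $\Delta_k$ is, up to an overall sign, the coefficient of the class of $k$ in the supertrace $\str$.

The first projection identifies $H_3(O_1)$ and $H_3(O_u)$ with $H_3(Y)=H^1_c(Y)$, and shows that $\partial w=z-uz$ for some $z\in H_3(O_1)$. Let $y$ be a compactly supported integral 1-cocycle on $Y$. On $\tX$ it is the coboundary of a function $\chi$ on vertices, and $\chi(cv)=\chi(v)+\varphi(c)$ for a homomorphism $\varphi\colon C\to\Z$. Choose a vertex $v_\sigma$ of each simplex equivariantly, and put $\nabla\sigma=\chi(v_\sigma)\sigma$.

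Then $[\partial,\nabla]$ is $\Z C$-linear and finite, and it sends each simplex to a combination of its faces. It is therefore a 3-cycle in $O_1$. Composing it with the augmentation gives $-y$, so its projection to $Y$ is dual to $\pm y$. For a suitable $y$, then, $w$ is represented by a finite endomorphism $B$ of degree zero with
\begin{equation}\label{B-eq}
[\partial,B]=(1-u)[\partial,\nabla].
\end{equation}

\textbf{Step 2:} \emph{finite chain maps have trace zero.} Let $R=\Z C[(1-u)^{-1}]$, a central localisation. For rational $k$ define a trace on $R$ by expanding $(1-u)^{-1}=1+u+\cdots$ and adding the coefficients of the conjugates of $k$. This sum is finite, by the formula for $r(ku)$. Let $\tr_k$ be its composite with $\str$.

The localised complex $\mathcal C_R$ has no homology below degree 2, since $\tX$ is simply connected and $u$ acts trivially on $H_0$. Let $\mathcal C_R^{lf}$ be the complex of arbitrary $R$-combinations of the basis simplices. By duality its homology is $H^{4-*}(Y;R)$. This vanishes above degree 2, and in degree 2 it is the $R$-dual of $H_2(\mathcal C_R)$.

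Since $\mathcal C_R$ is free, the inclusion $\mathcal C_R\to\mathcal C_R^{lf}$ is determined up to homotopy by its effect on $H_2$. That effect is the adjoint of the intersection form, which is zero. So there is an infinite matrix $D$ over $R$ with $\partial D+D\partial=1$.

Let $B'$ be a finite chain map of degree zero over $R/p$, with $p$ prime. The matrix of $\partial$ is finite in each row and column, so all sums below are finite, and
\begin{equation}\label{tracezero}
\tr_kB'=\tr_k(\partial\,DB')+\tr_k(DB'\,\partial)=0.
\end{equation}

\textbf{Step 3:} \emph{a congruence.} Put $A=(1-u)^{-1}B$, and for rational $k$ let
\[n(k)=\tr_kB,\qquad e(k)=\tr_kA=\sum_{j\geq0}n(ku^{-j}).\]
The function $n$ is supported on finitely many conjugacy classes. Fix a rational $k$. Choose $m>0$ such that $h^m\in\langle u\rangle$ for $h=k$ and for every rational $h$ with $n(h)\neq0$. We claim that
\begin{equation}\label{dold}
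e(k^p)\equiv e(k)\pmod p\qquad\text{for odd primes }p\nmid m.
\end{equation}

Work modulo $p$. Let $\varphi'$ be the derivation of $R$ with $\varphi'(c)=\varphi(c)c$. On coefficients of basis simplices, $\nabla$ acts as $\varphi'+\chi(v_\sigma)$. This formula extends $\nabla$ to $\mathcal C_R$, and shows that $\nabla^p=\nabla$. If $B'$ is finite and $R$-linear then so is $[\nabla,B']$, and $\tr_{k^p}[\nabla,B']=\varphi(k^p)\tr_{k^p}B'=0$.

By \eqref{B-eq}, $E=\nabla-A$ commutes with $\partial$. Jacobson's formula for the $p$th power of a sum \cite[\S V.7]{Jac} gives
\[E^p-E=A-A^p+L,\]
where $L$ is a Lie polynomial of degree $p$ in $\nabla$ and $A$. Thus $L$ is a sum of terms $[\nabla,B']$ and $[A,B']$ with $B'$ finite and $R$-linear, and so $\tr_{k^p}L=0$. Also $E^p-E$ is a finite $R$-linear chain map. By \eqref{tracezero}, $e(k^p)=\tr_{k^p}A^p$.

Now $A^p=(1-u^p)^{-1}B^p$. Modulo $p$ and commutators, $\str B^p$ is obtained from $\str B$ by raising each group element to the $p$th power. Suppose $h$ is rational, $n(h)\neq0$, and $(hu^j)^p$ equals $k'^p$ for a conjugate $k'$ of $k$. Then $r(hu^j)=r(k')$, so the $m$th powers of $hu^j$ and $k'$ also agree, and $hu^j=k'$. Non-rational $h$ cannot contribute. Hence $\tr_{k^p}A^p=e(k)$, which proves \eqref{dold}.

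\textbf{Step 4:} \emph{conclusion.} Put $J(k)=\sum_{j\in\Z}n(ku^j)$, which depends only on $k\langle u\rangle$. If $r(k)<0$, then $e(k^p)=0$ for large $p$, so $e(k)=0$. If $r(k)>0$, then $e(k^p)=J(k^p)$ for large $p$. By Dirichlet's theorem we may take $p\equiv1$ or $p\equiv-1$ modulo $m$, and we obtain $e(k)=J(k)=J(k^{-1})$.

Since $n(k)=e(k)-e(ku^{-1})$, it follows that $n(k)=0$ if $r(k)<0$ or $r(k)>1$. It also follows that $n(k)=J(k)=J(k^{-1})$ if $0<r(k)<1$. As $r(k^{-1}u)=1-r(k)$, in every case $n(k)=n(k^{-1}u)$.
\end{proof}

\subsection{Proof of Proposition \ref{existence}}
Write $\phi=\phi_{a,b}$. If $\phi(1,u,k)\neq0$, then $u=g'^n$ and $k=g'^m$ for a conjugate $g'$ of $g$, with $\phi(1,u,k)=\psi_{a,b}(0,n,m)$. So $k$ lies in the centraliser $C$ of $u$, and is rational with $r(k)=m/n\neq0,1$. Moreover
\[\phi(1,u,k^{-1}u)=\psi_{a,b}(0,n,n-m)=\psi_{a,b}(n,0,m)=-\phi(1,u,k).\]

The period of the closed form $\sum_k\phi(1,u,k)U_k$ on $w\in H_4(W,O_1\cup O_u)$ is $\pm\sum\phi(1,u,k)n_w(k)$, summed over conjugacy classes of $C$. By Lemma \ref{key}, the involution $k\mapsto k^{-1}u$ changes the sign of this sum, so the sum is zero. By de Rham's theorem there is a $C$-invariant form $\alpha_{1u}$ satisfying \eqref{weight}.

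The stabiliser of the ordered pair $(1,u)$ in $\pi\times\pi$ is $C$. Choose such a form for one $u$ in each conjugacy class, taking zero when $\phi(1,u,-)=0$. Extend equivariantly, and replace $\alpha_{ij}$ by $\frac12(\alpha_{ij}-\alpha_{ji})$. \qed

\section{Calculation for barbell diffeomorphisms}\label{sec:calc}

\subsection{The diffeomorphisms}
Let $N_0=S^1\times\frac12D^3\subset N$. Take a two-component unlink $S_1\sqcup S_2$ in a small ball in $N_0$, and join its components by a short arc through the basepoint. The group $\pi_1(N\setminus(S_1\cup S_2))$ is free on the generator $t$ of $\pi_1N$ and two meridians $\mu_1,\mu_2$.

For distinct non-zero integers $l,m$, choose an embedded based loop in $N_0$ representing
\[c=[t^l\mu_1t^{-l},\,t^m\mu_2t^{-m}].\]
Let $V\cong(S^1\times D^3)\natural(S^2\times D^2)\natural(S^2\times D^2)$ be a regular neighbourhood of the spheres, the arc and $c$. Then $\pi_1V\to\pi_1N$ is trivial.

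Inside $V$ take disjoint thickened barbells $\mathcal B$ and $\mathcal B'$. The first has cuffs $S_1,S_2$ and the short bar. The second has parallel cuffs $S_1',S_2'$, and its bar runs once around $c$ on the way. With $T,T'$ their twists, define
\[f_{l,m}=T'\circ T^{-1}.\]
Let $h_{l,m}$ be the straight line homotopy to $f_{l,m}$. It is supported in $N_0$.

\begin{lemma}\label{triple}
There are closed forms $\xi_1,\xi_2,\xi_3$ on $V$, dual to $S_1,S_2,c$, and closed forms $\hat\xi_p$ on $V\times I$, with the following properties. The form $\hat\xi_p$ equals $\xi_p$ near $V\times0\cup\partial V\times I$, and equals $f_{l,m}^*\xi_p$ near $V\times1$. Moreover $\int_{V\times I}\hat\xi_1\hat\xi_2\hat\xi_3=\pm1$.
\end{lemma}

\begin{proof}
Let $P_i\cong S^2\times I$ be the parallelism from $S_i$ to $S_i'$. The set $\mathcal B\cup P_1\cup\mathcal B'$ is simply connected, so we may take $\xi_3$ to vanish near it. Then $\xi_3$ integrates to $\pm1$ along the interval factor of $P_2$.

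Let $\sigma_i$ be a 1-form dual to $P_i$ and supported near it, with $d\sigma_i$ supported in $\mathcal B\cup\mathcal B'$. By (B2), $f_{l,m}^*\xi_i-\xi_i=d\zeta_i$ for $i=1,2$, where $\zeta_1=\pm\sigma_2$ and $\zeta_2=\pm\sigma_1$ up to forms supported in $\mathcal B\cup\mathcal B'$. Put $\hat\xi_i=\xi_i+d(\rho(s)\zeta_i)$ and $\hat\xi_3=\xi_3$. Since $\zeta_2\xi_3=0$, the integral is
\[\pm\int_V\zeta_1\xi_2\xi_3=\pm\int_{P_2}\xi_2\xi_3=\pm1.\qedhere\]
\end{proof}

Embed $N$ in $X$ along an element $g$ of infinite order. We always take the metric and the angular form to be Euclidean near $N$. The rest of this section proves the following.

\begin{proposition}\label{value}
Let $(\phi,\alpha)$ be a weight, and put $\psi(i,j,k)=\phi(g^i,g^j,g^k)$. Suppose each $\psi(i,j,-)$ has finite support. Then $[h_{l,m}]\in\G_0$ and
\[Z(h_{l,m})=\pm\big(\psi(l,m,0)+\psi(-l,-m,0)\big).\]
\end{proposition}

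From now on we index the diagonals of $\tN^2$ by integers. By Remark \ref{shrink} we may take $\varepsilon$ as small as we like.

\subsection{Reduction to $S^1\times S^3$}
Let $W_N$ be the interior of $\tN^2/\Z$, an open subset of $\tX^2/\pi$, and let $W'=W_N\setminus\bigcup_{n\neq0}\Delta_n$. The pair $(W',\Delta_0)$ is homotopy equivalent to $S^1\times(\bigvee S^3,\ast)$, so its fifth homology vanishes. By Remark \ref{obstruction}, $h_{l,m}$ has a primitive $\omega$ which equals $\vartheta$ outside a compact subset of $W_N\times I$ and vanishes near all the other diagonals. We can choose it independently of $X$.

For this primitive, $\Phi$ is supported in $N^2\times I$, and involves only $\psi$ and the restrictions of the forms $\alpha_{0n}$ to $W_N$. These restrictions do not affect the integral. Indeed $H^3(W_N,O_0\cup O_n)=0$, so two choices differ by $d\eta$ with $\eta=0$ on $O_0\cup O_n$. Then $H^*(d\eta)\,\omega_0\omega_n=d(H^*\eta\,\omega_0\omega_n)$, which has integral zero.

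It therefore suffices to prove the proposition for $X=S^1\times S^3$, using any weight with the function $\psi$.

\subsection{A normalised form}
Let $X=S^1\times S^3$. Write $z$ for the first coordinate of $\tX=\R\times S^3$, and put $W=\tX^2/\Z\cong S^1\times\R\times S^3\times S^3$. Let $V\subset V^1\subset V^2\subset V^3\subset N_0$ be successive collar enlargements. We denote their lifts by subscripts $n\in\Z$, and extend the $\xi_p$ to $V^3$.

Choose a 3-form $v$ on $S^3$ with integral 1, supported outside $D^3$. On $S^3\times S^3$ the form $v(y)-v(x)$ vanishes on the diagonal. Subtracting an exact form supported where $x,y\notin D^3$, we obtain a form $\upsilon$ that vanishes near the diagonal and changes sign under the swap. On $\tX^2$ we have $H^*\upsilon=\upsilon$.

\begin{lemma}\label{normal}
There is an invariant 3-form $\beta$ on $\tX^2$, preserved by the swap, with $d\beta=U$ and the following properties.
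\begin{enumerate}[(i)]
\item $\beta=\pm\frac12\sgn(z(y)-z(x))\,\upsilon$ when $|z(y)-z(x)|$ is large.
\item $\beta=0$ on $O_n$ and on $V^3_0\times V^3_n$, for $n\neq0$.
\item Near $V_0\times(\tX\setminus\Int V_0^3)$ we have $\beta=\theta_0(y)+\sum_{p=1}^3\xi_p(x)\theta_p(y)$. Here the $\theta_p$ are closed forms on $\tX\setminus\Int V_0^2$ which vanish on $V_n^3$ for $n\neq0$. The forms $\theta_1,\theta_2,\theta_3$ have compact support, and up to sign their periods are the linking numbers with the lifts of $S_1,S_2,c$ in $V_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $\upsilon$ is dual to the diagonal of $S^3\times S^3$, up to sign. So for a step function $\rho$ with limits $\pm\frac12$, the form $\pm d(\rho(z(y)-z(x))\upsilon)$ represents the same class as $U$ in $H^4_c(W)$. This gives $\beta$ satisfying (i).

Property (ii) now holds for large $|n|$. For the other $n\neq0$ we check the periods of $\beta$ on $O_n\cup(V_0^3\times V_n^3)\subset W$. By Mayer--Vietoris, its third homology is generated by $S^3\subset\Delta_n$ and by the products $c\times S_i$ and $S_i\times c$. The first period is zero, because that cycle can be slid to larger $|n|$ without crossing $O_0$. The others are linking numbers, which vanish because $c$ is a commutator of meridians. So we can achieve (ii) by subtracting an exact form. Now average $\beta$ under the swap.

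On $V_0^1\times(\tX\setminus\Int V_0^2)$ the form $\beta$ is closed. Let $\theta_0$ be its restriction to a slice $x=x_0$. Then $\beta-\theta_0$ has compact support and vanishes on each $V_0^1\times V_n^3$. By the K\"unneth formula, $\beta-\theta_0=\sum\xi_p\theta_p+d\eta$, where $\eta$ has the same two properties. The periods of the $\theta_p$ are linking numbers by Stokes' theorem.

Take a cut-off $\rho_1$ supported in $V_0^1$ and equal to 1 near $V_0$. Take $\rho_2$ vanishing near $V_0^2$ and equal to 1 near $\tX\setminus\Int V_0^3$. Subtract from $\beta$ the translates of $d(\rho_1(x)\rho_2(y)\eta)$ and their images under the swap. These have disjoint supports and do not affect (i) or (ii).
\end{proof}

By (ii), the forms $\alpha_{ij}=\sum_k\psi(i,j,k)\beta_k$ give a weight. We use this one.

Next we define a closed invariant form $\gamma$ on $(\tX^2\setminus\Delta_0)\times I$ which runs from $\beta-\vartheta$ to $F^*(\beta-\vartheta)$. Where $x\in V_0$ and $y\notin V_0^3$, put
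\begin{equation}\label{gamma}
\gamma=\theta_0(y)+\sum_p\hat\xi_p(x,s)\,\theta_p(y).
\end{equation}
Extend this by translation and by the swap. The definitions agree on overlaps, where both are zero. At all other points outside the translates of $V_0^3\times V_0^3$, put $\gamma=\beta-\vartheta$. The obstruction to extending $\gamma$ over $(V_0^3\times V_0^3\setminus\Delta_0)\times I$ with the required end values lies in $H_5(V\times V,\Delta_V)$. This group is zero because $V$ has the homotopy type of a 2-complex.

Put $\beta'=H^*\beta$. Then $\omega=\beta'-\gamma$ is a primitive for $h_{l,m}$: property (P2) follows from (ii) and (iii), and (P3) follows from (i).

\subsection{Proof of Proposition \ref{value}}
Expanding $\gamma=\beta'-\omega$ gives
\[-\frac16\sum\psi(i,j,k)\gamma_i\gamma_j\gamma_k=\Phi+\frac12\sum\psi(i,j,k)\,\omega_i\beta'_j\beta'_k-\frac16\sum\psi(i,j,k)\beta'_i\beta'_j\beta'_k.\]
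The sums are locally finite, since $\upsilon\upsilon=0$ and $\psi(i,j,-)$ has finite support. The last sum is pulled back from an 8-manifold, so it vanishes.

The middle sum has integral zero. To see this, let $0,j,k$ be distinct. The form $\beta_j\beta_k$ on $W$ is closed and vanishes on $O_0$. It also vanishes on a distant copy of $S^3\times S^3$, which generates $H_6(W,O_0)$. So $\beta_j\beta_k=d\eta$ with $\eta=0$ on $O_0$. Stokes' theorem gives $\int\omega_0H^*d\eta=0$, because $U\eta=0=\vartheta\eta$.

Thus $-Z(h_{l,m})$ is the integral of $\frac16\sum\psi(i,j,k)\gamma_i\gamma_j\gamma_k$. Over $V^3\times V^3$ at most one $\gamma_i$ is non-zero. Where $\gamma=\beta-\vartheta$, the integrand does not involve $ds$. So only the region $x\in V$, $y\notin V^3$ and its image under the swap contribute.

On the first region we use \eqref{gamma}. Write $\theta_p^i$ for the translate of $\theta_p$ associated with $V_i$. A term of degree 5 in $(x,s)$ must contain $\hat\xi_3$ once and two of $\hat\xi_1,\hat\xi_2$. So the contribution is
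\begin{equation}\label{contribution}
\pm\frac12\sum_{i,j}\sum_{p,q\in\{1,2\}}\psi(i,j,0)\int_{V\times I}\hat\xi_p\hat\xi_q\hat\xi_3\int_{\tX}\theta_p^i\theta_q^j\theta_3^0 .
\end{equation}

To evaluate the last integral, let $0,i,j$ be distinct and put $E=\tX\setminus\Int(V_i^2\cup V_j^2)$. The form $\theta_3^0$ is dual to a class in $H_2(E,V_0^2)$ with boundary $\pm c$. The group $H_2(E)$ is generated by spheres, on which a product of closed 1-forms has integral zero. So we may integrate $\theta_p^i\theta_q^j$ over any surface in $E$ bounded by the lift of $c$ in $V_0$.

In $\pi_1E$ that lift is $[x_1,x_2]$, where $x_1$ is a meridian of the $l$th lift of $S_1$, and $x_2$ is a meridian of the $m$th lift of $S_2$. Using a punctured torus, we obtain
\[\int_{\tX}\theta_p^i\theta_q^j\theta_3^0=\pm\big(\theta_p^i(x_1)\theta_q^j(x_2)-\theta_p^i(x_2)\theta_q^j(x_1)\big).\]
This is $\pm1$ if $\{(p,i),(q,j)\}=\{(1,l),(2,m)\}$, and zero otherwise. The two orderings contribute equally to \eqref{contribution}, which is therefore $\pm\psi(l,m,0)$ by Lemma \ref{triple}.

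The swap preserves orientation and, on these two regions, carries $\gamma_i$ to $\gamma_{-i}$. So the second region contributes $\pm\psi(-l,-m,0)$, with the same sign. \qed

\begin{corollary}\label{independent}
Suppose $\lambda=0$, and let $(a,b),(a',b')\in\mathcal A$. Then $Z_{a,b}(h_{a',b'})$ is $\pm2$ if $(a,b)=(a',b')$, and zero otherwise. Hence the classes $[h_{a,b}]$ form a basis of a free abelian subgroup of $\G(X)$.
\end{corollary}

\begin{proof}
Combine Propositions \ref{invariance}, \ref{existence} and \ref{value}. The classes commute by Section \ref{sec:N}.
\end{proof}

\section{Pseudo-isotopy versus isotopy}

To pass from $\G(X)$ to mapping classes we must bound the first group in \eqref{exact}.

\subsection{Loops of self-maps}
\begin{proposition}\label{loops}
If $\pi$ is infinite and $\pi_2X$ has finite rank, then $\pi_1\Map(X,\partial X)$ has finite rank. If $X$ is aspherical, the rank is at most $4$.
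\end{proposition}

\begin{proof}
By obstruction theory the group has a finite filtration. The first quotient is the group of elements of $\pi$ traced out by the basepoint. The others are subquotients of
\[H^j(X,\partial X;\pi_{j+1}X)\cong H_{4-j}(X;\pi_{j+1}X),\qquad1\leq j\leq4.\]

Traced elements are central and act trivially on $H_*(\tX)$. Suppose they contain $\Z^n$, and let $d$ be the top degree of $H_*(\tX;\Q)$. Then $H_{n+d}(\tX/\Z^n;\Q)\cong H_d(\tX;\Q)\neq0$, so $n\leq4$. This settles the aspherical case.

Put $P_j=\pi_jX\otimes\Q$ and $Q=H_3(\tX;\Q)\cong H^1(X,\partial X;\Q\pi)$. We claim that $H_j(X;L\otimes Q)$ is finite dimensional for $j\leq2$ and every finite dimensional $\Q\pi$-module $L$.

Let $\pi'$ be the fundamental group of $X\cup_{\partial X}(\partial X\times T^2)$. It is finitely presented and retracts onto $\pi$. Each $\pi_1T^2$ injects into $\pi'$, so $H^j(\partial X\times T^2;\Q\pi')=0$ for $j\leq1$. Hence $Q\otimes_{\Q\pi}\Q\pi'\cong H^1(\pi';\Q\pi')$.

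By Dunwoody's theorem \cite{Dun}, $\pi'$ is the fundamental group of a finite graph of groups with finite edge groups $G_e$ and finitely generated vertex groups $G_v$ having at most one end. The Mayer--Vietoris sequence becomes
\[0\to\bigoplus_vH^0(G_v;\Q\pi')\to\bigoplus_eH^0(G_e;\Q\pi')\to H^1(\pi';\Q\pi')\to0.\]
This is a resolution by finitely generated projective modules. Since $L$ extends to $\pi'$, all the groups $H_j(\pi;L\otimes Q)$ are finite dimensional. The claim follows, because the kernel of $H_2(X;L\otimes Q)\to H_2(\pi;L\otimes Q)$ is a quotient of $H_0(\pi;P_2\otimes L\otimes Q)$.

The simply connected space $\tX$ has reduced homology only in degrees 2 and 3. It is therefore rationally a wedge of spheres, and $P_*$ is a free graded Lie algebra. In particular the maps $P_3\to Q$ and $P_2\otimes P_3\to P_4$ are onto with finite dimensional kernels, and $P_5=[P_2,P_4]+[P_3,P_3]$. By the claim,
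\[H_3(X;P_2),\quad H_2(X;P_3),\quad H_1(X;P_4),\quad H_0(X;P_2\otimes P_4)\]
are all finite dimensional.

The last stage of the filtration is the image of the map $\kappa\colon\pi_5X\to\pi_1\Map(X,\partial X)$ which inserts a 5-sphere in a small ball of $X\times I$. It remains to show that $2\kappa[x,y]=0$ for $x,y\in\pi_3X$.

Represent $x$ by a generic immersion of $S^3$ in the interior of $X\times D^2$. It has trivial normal bundle and finitely many double points. Try to change the projection $X\times D^2\to X$ by inserting $y$ in every normal 3-disc. Along $S^3$ the obstruction is $\pm[x,y]$, and it can be concentrated at one point. At each double point the two insertions meet, and the obstruction is $\pm[ky,k'y]$, where the sign and $k,k'\in\pi$ do not depend on $y$.

We obtain a map on the complement of finitely many balls which is the projection on $\partial(X\times D^2)$. So $\kappa$ kills the sum of these obstructions. Replacing $y$ by $-y$ and subtracting gives $2\kappa[x,y]=0$.
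\end{proof}

\subsection{Diffeomorphisms}
\begin{proof}[Proof of Theorem \ref{A}]
Pairing with a fixed class maps $\pi_2X$ onto a left ideal of $\Z\pi$ of finite rank. Since $\pi$ is infinite, this ideal is zero. So $\lambda=0$, and Corollary \ref{independent} applies.

By \eqref{exact} and Proposition \ref{loops}, the map from the free abelian group on the $[h_{a,b}]$ to $\pi_0\Homeo(X,\partial X)$ has a kernel of finite rank. That kernel lies in the span of finitely many basis elements, which we discard. By Section \ref{sec:N}, the remaining $f_{a,b}$ commute up to smooth isotopy and are pseudo-isotopic to the identity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
In cases (1) and (2), $\pi_2X=0$ and $\pi$ is non-trivial and torsion free.

In case (3), $\pi_1M$ is a free product of finite groups and torsion free groups, so it has an element of infinite order. By the prime decomposition and the sphere theorem, $\pi_2M$ is generated as a module by finitely many disjoint embedded spheres. Attach 3-handles to $M\times I$ along these spheres in $M\times1$. The resulting manifold $X'$ has the same fundamental group, and $\pi_2X'=0$. Apply Theorem \ref{A} to $X'$ with $N\subset M\times I$. An isotopy of $M\times I$ rel boundary extends to $X'$ by the identity, so the classes are independent in $M\times I$ as well.
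\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Suppose every $f_{a,b}$ lies in the subgroup generated by finitely many diffeomorphisms homotopic to the identity. Choose smooth homotopies for these generators, and let $\Gamma\leqslant\G(X)$ be the subgroup they generate.

Since $X$ is aspherical, $H_5(\tX^2/\pi,\Delta_1)=0$. By Remark \ref{obstruction}, each chosen homotopy has a form $\omega$ satisfying (P1) and (P3). These forms all vanish where $d(x,y)>R$, for some $R$. Only finitely many conjugacy classes contain an element that moves some point of $\tX$ a distance at most $2R$.

So for large $a$, the support $\mathcal S$ of the weight defining $Z_{a,b}$ contains no such element. Then each $\omega$ is a primitive, and $\omega_i\omega_j=0$ whenever $i^{-1}j\in\mathcal S$. Hence $Z_{a,b}$ is defined and zero on $\Gamma$.

Take five such pairs $(a,b)$. Each $[h_{a,b}]$ lies in $\Gamma$ up to an element of a central subgroup of rank at most 4, by \eqref{exact} and Proposition \ref{loops}. So a non-trivial product of these five classes lies in $\Gamma$. This contradicts Corollary \ref{independent}.
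\end{proof}

\subsection{Pseudo-isotopies}
\begin{proof}[Proof of Theorem \ref{D}]
Choose pseudo-isotopies $F_{a,b}$ of $N$ ending at $f_{a,b}$. They commute up to isotopy. A topological pseudo-isotopy of $X$, followed by the projection to $X$, defines a class in $\G(X)$ that depends only on its isotopy class. By Section \ref{sec:N}, a product of the implanted $F_{a,b}$ gives the corresponding product of the $[h_{a,b}]$. So the $F_{a,b}$ are independent, by Corollary \ref{independent}.

On $N$, the obstruction $\Sigma$ lies in $\Wh_2(\Z)=0$, and $\Theta$ lies in the group $\Wh_1(\Z;\Z_2)$ of exponent two. Both are natural under codimension zero inclusions. So both vanish on the subgroup generated by the $F_{a,b}^2$.
\end{proof}

\subsection{Manifolds in which the diffeomorphisms are trivial}
\begin{proof}[Proof of Theorem \ref{E}]
Move $N$ off $A_1\cup A_2$, and let $\nu_1,\nu_2$ be commuting based meridians. We must show that inserting the loop $c$ in the bar does not change the twist with cuffs $(S_1,S_2)$.

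Choose arcs from $S_i$ to $A_i$ such that tubing along them identifies $t^a\mu_1t^{-a}$ with $\nu_1^{\pm1}$, and $t^b\mu_2t^{-b}$ with $\nu_2^{\pm1}$. Together with either bar, these arcs give a tree joining the four spheres.

The loop $c$ is null-homotopic in the complement of $S_1\#A_1\cup S_2\#A_2$. By (B1), the twist with these cuffs is the same for both bars. The same holds for the cuffs $(S_1,A_2)$, $(A_1,S_2)$ and $(A_1,A_2)$, since in their complements $\mu_1$ or $\mu_2$ is trivial. Cancelling these three factors in (B3) shows that $T'$ is isotopic to $T$.

If $X$ has an $S^2\times S^2$ summand, take $A_1=S^2\times\mathrm{pt}$, whose meridian is trivial, and let $A_2$ be a small unknotted sphere. In the $0$-trace of the Borromean rings, two of the components bound disjoint standard discs in $D^4$, which the cores of their 2-handles complete to spheres $A_1,A_2$. The third 2-handle is attached along the commutator of their meridians. All linking numbers and framings are zero, so $\lambda=0$.
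\end{proof}

\begin{thebibliography}{99}

\bibitem{Bass} H.~Bass, \emph{Euler characteristics and characters of discrete groups}, Invent. Math. \textbf{35} (1976), 155--196.

\bibitem{BG1} R.~Budney and D.~Gabai, \emph{Knotted 3-balls in $S^4$}, arXiv:1912.09029.

\bibitem{BG2} R.~Budney and D.~Gabai, \emph{On the automorphism groups of hyperbolic manifolds}, Int. Math. Res. Not. (2025), no.~7, rnaf083.

\bibitem{Cha} J.~C.~Cha, \emph{Topological mapping class groups of non-simply connected 4-manifolds}, arXiv:2610.26400.

\bibitem{Dun} M.~J.~Dunwoody, \emph{The accessibility of finitely presented groups}, Invent. Math. \textbf{81} (1985), 449--457.

\bibitem{FGHK} E.~Fern\'andez, D.~T.~Gay, D.~Hartman and D.~Kosanovi\'c, \emph{Grasper families of spheres in $S^2\times D^2$ and barbell diffeomorphisms of $S^1\times S^2\times I$}, arXiv:2412.07467.

\bibitem{GN} D.~Galvin and I.~Nonino, \emph{Pseudo-isotopy versus isotopy for homeomorphisms of 4-manifolds}, arXiv:2506.11905.

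\bibitem{HW} A.~Hatcher and J.~Wagoner, \emph{Pseudo-isotopies of compact manifolds}, Ast\'erisque \textbf{6} (1973).

\bibitem{Igusa} K.~Igusa, \emph{Second obstruction to pseudoisotopy in dimension 3}, preprint, 2021.

\bibitem{Jac} N.~Jacobson, \emph{Lie algebras}, Interscience, 1962.

\bibitem{Kos} D.~Kosanovi\'c, \emph{Diffeomorphisms of 4-manifolds from graspers}, Proc. Lond. Math. Soc. \textbf{131} (2025), e70065.

\bibitem{KT} G.~Kuperberg and D.~Thurston, \emph{Perturbative 3-manifold invariants by cut-and-paste topology}, arXiv:math/9912167.

\bibitem{Les} C.~Lescop, \emph{On the cube of the equivariant linking pairing for knots and 3-manifolds of rank one}, arXiv:1008.5026.

\bibitem{LXZ} J.~Lin, Y.~Xie and B.~Zhang, \emph{Pseudo-isotopies of 3-manifolds with infinite fundamental groups}, preprint, 2026.

\bibitem{Liu} Y.~Liu, \emph{Barbell twists are natural}, arXiv:2608.02801.

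\bibitem{Niu} W.~Niu, \emph{Mapping class groups of negatively curved four-manifolds}, arXiv:2609.24562.

\bibitem{Singh} O.~Singh, \emph{Pseudo-isotopies and diffeomorphisms of 4-manifolds}, arXiv:2111.15658.

\bibitem{Wall} C.~T.~C.~Wall, \emph{Surgery on compact manifolds}, 2nd ed., Amer. Math. Soc., 1999.

\bibitem{Wat} T.~Watanabe, \emph{Theta-graph and diffeomorphisms of some 4-manifolds}, arXiv:2005.09545.

\end{thebibliography}

\end{document}
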